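\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Stable Critical Points of the Anisotropic Isoperimetric Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed Riemannian manifold, every volume-constrained stable critical point of an elliptic surface energy with small volume and small energy is a smooth convex perturbation of a tangent Wulff shape. No minimality, diameter bound or bound on the isoperimetric ratio is assumed. For even integrands we also prove an a priori area estimate for stable boundaries with nonzero anisotropic mean curvature. It implies that, in every dimension, Wulff shapes are the only connected, properly embedded hypersurfaces of $\R^n$ with nonzero constant anisotropic mean curvature and finite Morse index.
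\end{abstract}

\maketitle

\section{Introduction}

The equilibria of a surface energy that one can observe are the stable ones, and a small stable equilibrium is expected to have the shape given by the Wulff construction. For global minimizers this is well understood; see \cite{MJ} for the perimeter on closed manifolds and \cite{FM} for anisotropic energies with a potential. Local minimizers in $\R^n$ were studied in \cite{CM} and, for elliptic energies under smoothness and diameter assumptions, in \cite{DMMN}. On a closed manifold, De Rosa and Neumayer \cite{DRN} proved that a set of small volume $v$ is close to a tangent Wulff shape if it is minimizing in the $\epsilon_0v^{1/n}$-neighborhood of its boundary and has energy at most $\kappa v^{(n-1)/n}$. Their volume threshold depends on $\epsilon_0$ and $\kappa$. The theorem therefore does not describe arbitrary local minimizers, let alone stable critical points.

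Stability alone does determine the shape of a closed hypersurface of $\R^n$. This is due to Barbosa and do Carmo \cite{BdC} for the area and to Palmer \cite{Pal} for elliptic energies. Grosjean and Roth \cite{GR} gave a Riemannian version for the area, for hypersurfaces already known to lie in a small ball. Without compactness one meets do Carmo's question \cite{dC}: must a complete stable hypersurface of $\R^n$ with nonzero constant mean curvature be compact? For the area the answer is yes in low dimensions \cite{dS,LR,Che,ENR,CHL,Wan}. For properly embedded hypersurfaces of finite index it is yes in all dimensions. This was proved by Ilias, Nelli and Soret \cite{INS} under a curvature bound (see also \cite{NP}), and recently by Niu \cite{Niu} without one. To our knowledge, no such result is known for a general elliptic integrand, even in $\R^3$. The basic obstacle in the anisotropic theory is the lack of local area bounds for critical points; see \cite{All74} and the introduction of \cite{DPDRL}.

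In this paper we classify the small stable sets of a closed manifold, and we answer the anisotropic form of do Carmo's question for proper embeddings and even integrands. The second result rests on a local area bound of a new kind.

Let $(M,g)$ be a Riemannian manifold of dimension $n\ge3$. An \emph{elliptic integrand} is a function $F:TM\to[0,\infty)$ that is positively one-homogeneous on each fiber, smooth and positive off the zero section, and has $D^2_\nu F(x,\nu)$ positive definite on $\nu^\perp$. It is \emph{even} if $F(x,-\nu)=F(x,\nu)$. The energy of a set and the tangent Wulff shape at $p$ are
\[
\F(\W)=\int_{\pa^*\W}F(x,\nu)\,d\Hi^{n-1},\qquad K_p=\{y\in T_pM: g(y,\nu)<F(p,\nu)\text{ for all }\nu\ne0\}.
\]
We work with \emph{almost smooth} open sets $\W$. Their boundary is a smooth hypersurface $\Sigma$ outside a closed $\Hi^{n-3}$-null set; see Section~\ref{ssec:as} for the precise definition. We write $S$ for the shape operator of $\Sigma$ and $H_F$ for its anisotropic mean curvature, both with respect to the outer normal.

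The set $\W$ is \emph{critical} if $H_F$ equals a constant $\lambda$ on $\Sigma$. In that case $Q$ denotes the second variation of $\F-\lambda|\cdot|$, as a quadratic form in the normal speed $u\in C_c^\infty(\Sigma)$. The \emph{index} of $\W$ is the supremum of the dimensions of subspaces on which $Q$ is negative definite. We call $\W$ \emph{stable in} an open set $V$ if $Q\ge0$ on $C_c^\infty(\Sigma\cap V)$, and \emph{volume-constrained stable} if $Q(u)\ge0$ whenever $\int_\Sigma u=0$. Every volume-constrained local minimizer, however small its neighborhood of minimality, is almost smooth and volume-constrained stable.

\begin{theorem}\label{thm:closed}
Let $(M,g)$ be a closed connected manifold of dimension $n\ge3$ and let $F$ be an elliptic integrand. There are positive constants $\lambda_0,c_0,C$ and $C_k$, $k\in\mathbb N$, depending only on $g$, $F$ and $k$, with the following property. Every volume-constrained stable set $\W$ with $0<|\W|\le|M|/2$ and $H_F=\lambda$ is of one of two types.
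\begin{itemize}
\item[(i)] \emph{Drop:} $\lambda\ge\lambda_0$. Setting $r=(n-1)/\lambda$, there are $p\in M$ and $\varphi\in C^\infty(\pa K_p)$ with
\[
\W=\exp_p\big\{rt(1+\varphi(y))y:\ y\in\pa K_p,\ 0\le t<1\big\},\qquad \|\varphi\|_{C^k}\le C_kr\ \text{ for all }k.
\]
Moreover, $\W$ is geodesically convex, and the function $\mathcal V(x)=|K_x|$ satisfies $|d\mathcal V(p)|\le Cr$.
\item[(ii)] \emph{Film:} $|\lambda|<\lambda_0$ and $\F(\W)\ge c_0$. If $F$ is even, then also $\lambda^4\F(\W)\le C|\W|$.
\end{itemize}
In particular, $\W$ is a drop whenever $\F(\W)<c_0$.
\end{theorem}

\begin{theorem}\label{thm:rigid}
Let $F=F(\nu)$ be an even elliptic integrand on $\R^n$, $n\geq3$, with Wulff shape $K$. Let $\W$ be almost smooth in $\R^n$, with nonempty boundary.
\begin{itemize}
\item[(a)] If $\W$ is critical with $\lambda>0$ and has finite index, then $\W$ is a finite union of disjoint translates of $\frac{n-1}{\lambda}K$. In particular, a connected, properly embedded hypersurface with nonzero constant anisotropic mean curvature and finite index is, up to translation and dilation, $\pa K$.
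\item[(b)] More generally, $\pa\W$ is bounded if $\inf_\Sigma H_F>0$ and, for some $\delta>0$, the inequality $\delta\int_\Sigma|S|^2u^2\le\int_\Sigma|\nabla u|^2$ holds for all $u\in C_c^\infty(\Sigma)$ supported outside a fixed compact subset of $\R^n$.
\end{itemize}
\end{theorem}

Theorem~\ref{thm:rigid} and the last inequality in Theorem~\ref{thm:closed}(ii) come from a local estimate. An integrand on $U\subset\R^n$ is \emph{$\Lambda$-elliptic} if $\|F\|_{C^3(U\times S^{n-1})}\le\Lambda$ and, for $|\nu|=1$, we have $F\ge\Lambda^{-1}$ and $D_\nu^2F\ge\Lambda^{-1}$ on $\nu^\perp$.

\begin{theorem}\label{thm:area}
Let $F$ be even and $\Lambda$-elliptic on $B_1\subset\R^n$, and let $\W$ be almost smooth in $B_1$ with $\pa\W\cap B_{1/2}\neq\emptyset$. Let $\lambda>0$. Assume that either $H_F\ge\lambda$ on $\Sigma$ or $H_F\le-\lambda$ on $\Sigma$, and that
\begin{equation}\label{eq:S}
\int_\Sigma|S|^2u^2\le\Lambda\int_\Sigma\big(|\nabla u|^2+u^2\big)\qquad\text{for all }u\in C_c^\infty(\Sigma).
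\end{equation}
Then, with $C=C(n,\Lambda)$,
\[
\lambda\le C\qquad\text{and}\qquad \lambda^4\,\Hi^{n-1}(\Sigma\cap B_{1/2})\le C\,|\W\cap B_1|.
\]
\end{theorem}

Stability in $B_1$ implies \eqref{eq:S} for a suitable $\Lambda$. Thus in every dimension the index controls the energy. For the area in three-manifolds, bounds of this type are due to Bourni, Sharp and Tinaglia \cite{BST}.

\begin{corollary}\label{cor:index}
Let $(M,g)$ be closed, $n\geq 3$, and let $F$ be an even elliptic integrand. If $\W$ is critical with $\lambda\ne0$ and has index at most $I$, then
\[
\F(\W)\le C\max\{\lambda^{-4},|\lambda|\}\,|\W|,\qquad\text{and}\qquad \F(\W)\le C|\lambda|^{1-n}\ \text{ if }|\lambda|\ge1,
\]
where $C=C(g,F,I)$.
\end{corollary}

\begin{remark}
For a drop, $r$ is comparable to $|\W|^{1/n}$. A set with $\F(\W)\le\kappa v^{(n-1)/n}$ and $v$ small has $\F(\W)<c_0$. Hence Theorem~\ref{thm:closed} contains the main theorem of \cite{DRN} for smooth $F$ and $n\ge3$; that paper also allows $C^{2,\alpha}$ integrands and $n=2$. Films cannot be excluded. For a translation invariant integrand on a flat torus, any finite union of parallel slabs is a local minimizer with $\lambda=0$. Its volume can be arbitrarily small and its energy arbitrarily large.
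\end{remark}

\begin{remark}
For the area and smooth boundaries, Theorem~\ref{thm:rigid}(a) is Niu's theorem. Part (b) requires neither constant mean curvature, nor a particular value of $\delta$, nor a curvature bound. It appears to be new for the area as well.
\end{remark}

\begin{remark}
Theorem~\ref{thm:area} is false without evenness. Let $K\subset\R^3$ be smooth and uniformly convex, and suppose that near $e_3$ and $-e_3$ respectively its boundary is
\[
\{x_3=1-\tfrac14x_1^2-\tfrac12x_2^2\}\qquad\text{and}\qquad\{x_3=-1+\tfrac12x_1^2+\tfrac14x_2^2\}.
\]
Let $F$ be its support function. For small $\epsilon>0$, the graph $x_3=\frac\epsilon2(x_2^2-x_1^2)$ over the unit disk has $H_F=\epsilon$ for \emph{both} orientations. Stacks of its vertical translates bound stable sets of arbitrarily large perimeter. We do not know whether Theorem~\ref{thm:rigid} holds for non-even $F$. We also do not claim that the exponent $4$ is optimal.
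\end{remark}

We now describe the proofs. A boundary of very large area consists mostly of nearly parallel sheets with alternating orientations. If $F$ is even, the mean curvatures of neighboring sheets should cancel, which is incompatible with $H_F\ge\lambda$. When the curvature is bounded, this can be made precise with an embedded one-sided tube, as in \cite{INS}. We have only an $L^2$ bound on $S$, relative to the unknown area. The sheets may thus be joined by many necks, and need not come in pairs.

We avoid pairing them. In Section~\ref{sec:approx} we show that the unoriented tangent plane of \emph{any} embedded hypersurface is close in $L^2$ to an ambient Lipschitz function, with constants that do not depend on the area. In Section~\ref{sec:area} we insert two such approximations, at scales $r$ and $r^2$, into the integral of $H_F$. This turns the integral into a Jacobian over $\W$ and gives, locally,
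\[
\Big|\int_\Sigma H_F\Big|\lesssim r\int_\Sigma(1+|S|^2)+r^{-3}|\W|\qquad\text{for all }0<r\le1.
\]
The inequality uses no equation. A planar relative is the elastic isoperimetric inequality of \cite{BH,FKN}. Theorem~\ref{thm:area} follows from it by absorption.

The description of drops, in Section~\ref{sec:drop}, is independent of these two sections. When $\lambda$ is large, volume-constrained stability is a Poincar\'e inequality on $\Sigma$ at scale $1/\lambda$. It concentrates the area near one point and yields energy and diameter bounds without any competitor. The test function of \cite{BdC,Pal} then shows that $\Sigma$ is almost umbilical. Smoothness comes from a De Giorgi iteration for the tilt, an idea we take from Bellettini \cite{Bel}; see also Allard \cite{All83}.

\section{Preliminaries}

\subsection{Notation and charts}\label{ssec:charts}
We set $m=n-1$ and $P(V)=\Hi^m(\Sigma\cap V)$. Integrals with no domain are taken over $\Sigma$ with respect to $\Hi^m$. A bar denotes the average over $\Sigma$, and $\nabla$ is the tangential gradient. Positive constants $c,C$ depend only on $n,\Lambda$, or on $g,F$, unless stated otherwise.

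On a closed manifold we use volume-preserving charts. Let $J(y)\,dy$ be the volume form in normal coordinates at $p$, and replace $y_1$ by $\int_0^{y_1}J(t,y_2,\dots,y_n)\,dt$. This gives charts $\psi_p:B_{r_0}\to M$ such that $\psi_p(0)=p$, $d\psi_p(0)$ is an isometry, and the volume form is $dx$. The radius and all derivative bounds are uniform in $p$. In the chart, $\F$ is the Euclidean energy with integrand
\[
F_p(x,\nu)=F\big(\psi_p(x),(\nu\circ d\psi_p(x)^{-1})^\sharp\big).
\]
This integrand is $\Lambda$-elliptic for some $\Lambda=\Lambda(g,F)$, and it is even if $F$ is. The Wulff shape of $F_p(x,\cdot)$ is $d\psi_p(x)^{-1}K_{\psi_p(x)}$. Since both energy and volume are preserved, so are $H_F$, the index and the notions of stability. Magnifying a ball of radius at most $1$ to unit size preserves $\Lambda$-ellipticity and \eqref{eq:S}.

\subsection{Almost smooth sets}\label{ssec:as}
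Let $\W\subset U$ be open sets. Let $\Sigma$ be the set of points of $U\cap\pa\W$ near which $\W$ is a smooth subgraph, and let $Z=(U\cap\pa\W)\setminus\Sigma$. We call $\W$ \emph{almost smooth in $U$} if
\begin{itemize}
\item $\Sigma$ is dense in $U\cap\pa\W$ and $\Hi^{n-3}(Z)=0$;
\item $\rho^{-m}P(B_\rho(x))$ is bounded for small $\rho$, locally uniformly in $x\in U$.
\end{itemize}
The second bound is only qualitative and never enters our constants. Smooth open sets are almost smooth.

Suppose that $\W$ minimizes $\F$ among sets of the same volume that differ from it only in some neighborhood of $\pa\W$. By Almgren's volume-fixing variations \cite{Alm}, $\W$ is an almost minimizer, with constants depending on $\W$. It therefore satisfies density estimates and is smooth outside a closed $\Hi^{n-3}$-null set \cite{SSA,DPM}. So its open representative is almost smooth, and it is clearly volume-constrained stable.

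Given a compact set $V\subset U$, cover $Z\cap V$ by finitely many balls centered on $Z$ with $\sum\rho_i^{n-3}$ small. This produces Lipschitz functions $0\le\zeta_j\le1$ that vanish near $Z\cap V$ and satisfy
\begin{equation}\label{eq:cut}
\zeta_j\to1\ \text{ pointwise on }\Sigma,\qquad \int|\nabla\zeta_j|^2\to0 .
\end{equation}
Let $\mathcal A$ be the class of bounded, locally Lipschitz functions $u$ on $\Sigma$ that vanish outside a compact subset of $U$ and have $\nabla u\in L^2$. By \eqref{eq:cut} and Fatou's lemma, \eqref{eq:S} extends to $\mathcal A$. So does the Michael--Simon inequality \cite{MS}, which we use in $\R^n$ in the form
\begin{equation}\label{eq:MS}
\|u\|_{L^{m/(m-1)}(\Sigma)}\le C(n)\int\big(|\nabla u|+|S||u|\big).
\end{equation}

\subsection{First and second variation}
We refer to \cite{All83,FM} for the variation formulas. With $S=\nabla\nu$, one has
\begin{equation}\label{eq:H}
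H_F=\tr(aS)+b,\qquad a=D^2_\nu F(x,\nu),
\end{equation}
where $b$ is a smooth function of $(x,\nu)$. In $\R^n$, $b=\sum_i\pa_{x_i}\pa_{\nu_i}F$. If $F$ is even, then $a$ is even and $b$ is odd in $\nu$.

Let $\W$ be critical in $U\subset\R^n$. By \eqref{eq:cut} and the Gauss--Green formula, every $X\in C^1_c(U;\R^n)$ satisfies
\begin{equation}\label{eq:first}
\int D_xF\cdot X+F\dv X-\nu\cdot(DX\,D_\nu F)=\lambda\int X\cdot\nu=\lambda\int_\W\dv X .
\end{equation}
Take $X=\eta x$, where $\eta$ is a standard cutoff between $B_\rho$ and $B_{2\rho}$. The left side is $\int\eta(mF+x\cdot D_xF)$ plus terms supported in the annulus. Hence, for $\rho\le\rho_0(n,\Lambda)$,
\begin{equation}\label{eq:mink}
cP(B_\rho)\le CP(B_{2\rho}\setminus B_\rho)+\lambda\int\eta\,x\cdot\nu .
\end{equation}
In particular,
\begin{equation}\label{eq:hole}
P(B_\rho)\le CP(B_{2\rho}\setminus B_\rho)\qquad\text{if }\rho\le c\min\{1,|\lambda|^{-1}\}.
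\end{equation}

Now let $\W$ be critical in $(M,g)$. Under a variation with normal speed $u$, the derivative of $H_F$ is $-Lu$, and $Q(u)=-\int uLu$. The operator $L$ is symmetric with principal part $\tr(a\nabla^2)$. Therefore
\[
Lu=\dv(a\nabla u)+qu,\qquad Q(u,w)=\int a(\nabla u,\nabla w)-quw,\qquad q=L1 .
\]
Along parallel hypersurfaces, $\nu$ is parallel and $S'=-S^2+O(1)$. So \eqref{eq:H} gives $q=\tr(aS^2)+O(1+|S|)$, and
\begin{equation}\label{eq:q}
c|S|^2-C\le q\le C(1+|S|^2).
\end{equation}
Thus stability in $B_1$ implies \eqref{eq:S}, after enlarging $\Lambda$.

\begin{lemma}\label{lem:L}
Let $\W$ be critical in $U\subset\R^n$. Let $\mathbf b$ be the gradient of $\tr(a(x,\nu)S)+b(x,\nu)$ in $x$, with $\nu$ and $S$ frozen. If $\Psi$ is smooth and one-homogeneous on $\R^n\setminus\{0\}$, then
\[
L\Psi(\nu)=\tr\big(aS\,D^2\Psi(\nu)\,S\big)-\mathbf b\cdot D\Psi(\nu),\qquad L(x\cdot\nu)=\tr(aS)-\mathbf b\cdot x .
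\]
\end{lemma}

\begin{proof}
Let $Y=D\Psi(\nu)$ or $Y=x$. In both cases $\nabla Y$ maps each tangent plane of $\Sigma$ into itself. So the variation $x+tY$ leaves $\nu$ unchanged and replaces $S$ by $S(\mathrm{Id}+t\nabla Y)^{-1}$. Its normal speed is $\Psi(\nu)$ or $x\cdot\nu$. Now differentiate \eqref{eq:H} at $t=0$.
\end{proof}

\subsection{A lower density bound}

\begin{lemma}\label{lem:dens}
Let $\W$ be almost smooth in $B_1$ and satisfy \eqref{eq:S}. If $x\in\pa\W$ and $B_\rho(x)\subset B_1$, then $P(B_\rho(x))\ge c(n,\Lambda)\rho^m$.
\end{lemma}

\begin{proof}
Since $\Sigma$ is dense in $\pa\W$, we may assume $x\in\Sigma$. Put $\theta(\rho)=\rho^{-m}P(B_\rho(x))$, and let $\eta$ be a cutoff between $B_{\rho/2}(x)$ and $B_\rho(x)$. By Cauchy--Schwarz and \eqref{eq:S}, $\int|S|\eta\le C\rho^{-1}P(B_\rho(x))$. Then \eqref{eq:MS} gives $\theta(\rho/2)\le C\theta(\rho)^{m/(m-1)}$. If $\theta(\rho)$ were below a small constant, $\theta(2^{-j}\rho)$ would tend to zero. This is impossible at a point of $\Sigma$.
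\end{proof}

\section{Approximating the tangent plane of an embedded hypersurface}\label{sec:approx}

We encode the unoriented tangent plane by the matrix $T=\nu\otimes\nu$. The point of the next proposition is that its constants do not depend on the area or on the number of sheets.

\begin{proposition}\label{prop:approx}
Let $Z\subset B_2\subset\R^n$ be relatively closed with $\Hi^{n-2}(Z)=0$, and let $\Sigma$ be a smooth hypersurface properly embedded in $B_2\setminus Z$. For each $r\in(0,1]$ there is a map $\Theta_r:\R^n\to\R^{n\times n}$ with
\[
|\Theta_r|\le C,\qquad\Lip\Theta_r\le\frac Cr,\qquad\int_{\Sigma\cap B_1}|T-\Theta_r|^2\le Cr^2\int_\Sigma|S|^2,
\]
where $C=C(n)$.
\end{proposition}

We first prove a pointwise inequality of the kind used by Haj\l asz \cite{Haj} to describe Sobolev functions, and then apply McShane's extension formula. What is new is that the inequality involves the \emph{ambient} distance. It holds because two nearby sheets with different slopes would have to cross.

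\begin{proof}
We may assume that $r\le1/20$, that $\Sigma\cap B_1\neq\emptyset$ and that $S\in L^2$.

\emph{Step 1: Lifting paths.} Fix a unit vector $e$ and let $\pi$ be the orthogonal projection onto $e^\perp$. Where $\nu\cdot e\ne0$, let $\sigma=-\pi\nu/(\nu\cdot e)$ be the slope of $\Sigma$ as a graph over $e^\perp$. Set
\[
\Sigma_e=\{x\in\Sigma\cap B_1:|\nu\cdot e|\ge\tfrac12\},\qquad\Sigma'=\{x\in\Sigma:\nu\cdot e\neq0,\ |\sigma|<3\}.
\]
Then $|\sigma|<2$ on $\Sigma_e$. On $\Sigma'$ the map $\pi$ is a local diffeomorphism and $|\nabla\sigma|\le C|S|$.

Let $B'$ be the ball of radius $r$ about $0$ in $e^\perp$. For $h=(h_1,h_2)\in B'\times B'$, let $\gamma_h:[0,2]\to B'$ be the piecewise affine path that passes through $0,h_1,h_2$ at times $0,1,2$. Its length is at most $3r$. For $x\in\Sigma_e$, let $x^h(t)$ be the maximal lift of $\pi x+\gamma_h(t)$ to $\Sigma'$ starting at $x$. The lift has length less than $10r$, so it stays in $B_{3/2}$.

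Put $\omega(x,h)=\infty$ if the path $\pi x+\gamma_h$ meets $\pi(Z)$. Otherwise put
\[
\omega(x,h)=\int\Big|\frac d{dt}\sigma(x^h(t))\Big|\,dt,
\]
where the integral is over the interval of existence of the lift. If $\omega(x,h)<1$, the lift exists on all of $[0,2]$. Indeed, at the end of its interval of existence it converges to a point of $B_2\setminus Z$. This point lies in $\Sigma$ and has $|\sigma|<3$, so the lift can be continued.

Fix $h$. Since $\Hi^{n-2}(Z)=0$, the set $\pi(Z)-\gamma_h([0,2])$ is $\Hi^{n-1}$-null. Hence for almost every $x\in\Sigma_e$ the path misses $\pi(Z)$. For fixed $t$, the map $x\mapsto x^h(t)$ is injective on its domain, by uniqueness of lifts. It preserves the measure $|\nu\cdot e|\Hi^{n-1}$, because it is locally a translation in the coordinates $\pi$. By Cauchy--Schwarz in $t$ and a change of variables,
\[
\int_{\Sigma_e}\omega(x,h)^2\,d\Hi^{n-1}(x)\le Cr^2\int_\Sigma|S|^2 .
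\]
Let $\omega_e(x)$ be the average of $\omega(x,h)$ over $h\in B'\times B'$. By Jensen's inequality,
\begin{equation}\label{eq:omega}
\int_{\Sigma_e}\omega_e^2\le Cr^2\int_\Sigma|S|^2 .
\end{equation}

\emph{Step 2: Sheets cannot cross.} We claim that for all $x,x'\in\Sigma_e$,
\begin{equation}\label{eq:cross}
|\sigma(x)-\sigma(x')|\le C\Big(\omega_e(x)+\omega_e(x')+\frac{|x-x'|}r\Big).
\end{equation}
Let $\delta$ be any number larger than the sum in parentheses, and let $w=\sigma(x)-\sigma(x')$. We must show that $|w|\le C\delta$. As $|w|\le4$, we may assume that $\delta$ is below a small dimensional constant, and that $w\ne0$.

Choose $h$ uniformly at random in $B'\times B'$. Set $y_i=\pi x+h_i$ and $h_i'=y_i-\pi x'$. Each of the following three events has probability at most $1/100$:
\[
\omega(x,h)>100\delta;\qquad h'\notin B'\times B';\qquad h'\in B'\times B'\ \text{ and }\ \omega(x',h')>100\delta .
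\]
For the first and third this is Markov's inequality. For the second it follows from $|x-x'|<\delta r$. On the other hand, for a suitable $c_n>0$ the event
\begin{equation}\label{eq:sign}
w\cdot h_1\ge c_nr|w|,\qquad w\cdot h_2\le-c_nr|w|
\end{equation}
has probability $1/16$. So we can fix $h$ that satisfies \eqref{eq:sign} and avoids the three events above.

The lifts $x^h$ and $(x')^{h'}$ then exist on $[0,2]$. Along each of them the slope stays within $100\delta$ of its initial value. For $t\in[1,2]$ both lifts lie over the same segment $[y_1,y_2]$, so they are the graphs of continuous functions $f,f'$ on that segment. Integrating the slope along the lifts gives
\[
|f(y)-x\cdot e-\sigma(x)\cdot(y-\pi x)|\le300\delta r,\qquad|f'(y)-x'\cdot e-\sigma(x')\cdot(y-\pi x')|\le300\delta r .
\]
Consequently
\[
|f(y)-f'(y)-w\cdot(y-\pi x)|\le600\delta r+3|x-x'|\le603\delta r .
\]
If $c_n|w|\le603\delta$, we are done. Otherwise \eqref{eq:sign} shows that $f-f'$ changes sign, so the two lifts pass through a common point. Since $\Sigma$ is embedded, it has only one slope at that point. Hence $|w|\le200\delta$, and \eqref{eq:cross} follows.

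\emph{Step 3: Extension.} For any unit vectors $\nu,\nu'$, one of the two bisectors of the lines $\R\nu$ and $\R\nu'$ makes an angle of at most $\pi/4$ with both. So if $\mathcal N$ is a finite $\frac15$-net of $S^{n-1}$, any two points of $\Sigma\cap B_1$ lie in a common $\Sigma_e$ with $e\in\mathcal N$. On $\Sigma_e$, the matrix $T$ is a Lipschitz function of $\sigma$. With $\omega=\sum_{e\in\mathcal N}\omega_e1_{\Sigma_e}$, we obtain
\[
|T(x)-T(x')|\le C_1\big(\omega(x)+\omega(x')+|x-x'|/r\big)\qquad\text{for all }x,x'\in\Sigma\cap B_1 .
\]
Define the $(k,l)$ entry of $\Theta_r(y)$ by truncating
\[
\inf_{x\in\Sigma\cap B_1}\big\{T_{kl}(x)+C_1\omega(x)+C_1|x-y|/r\big\}
\]
to $[-1,1]$. This function is $C_1/r$-Lipschitz, and on $\Sigma\cap B_1$ it differs from $T_{kl}$ by at most $C_1\omega$. We conclude by \eqref{eq:omega}.
\end{proof}

\section{The area estimate}\label{sec:area}

In this section we prove Theorem~\ref{thm:area} and deduce Theorem~\ref{thm:rigid} and Corollary~\ref{cor:index}.

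\subsection{Cancellation of curvature}

\begin{proposition}\label{prop:cancel}
Let $\W$ be almost smooth in $B_2$, with $W:=\int(1+|S|^2)<\infty$. Let $A(x,\nu)$ be a matrix-valued function and $\beta(x,\nu)$ a real function on $\R^n\times S^{n-1}$. Assume that both are $1$-Lipschitz and vanish for $x\notin B_{1/2}$, that $A$ is even in $\nu$, and that $\beta$ is odd in $\nu$. Then for all $r\in(0,1]$,
\[
\Big|\int\tr(AS)+\beta\Big|\le C(n)\big(rW+r^{-3}|\W\cap B_1|\big).
\]
\end{proposition}

\begin{proof}
Mollifying $\Theta_r$ at scale $r^2$ changes it by at most $Cr$. So we may assume that $\Theta_r$ is smooth, with $\Lip\Theta_r\le C/r$ and
\begin{equation}\label{eq:theta}
\|T-\Theta_r\|_{L^2(\Sigma\cap B_1)}\le CrW^{1/2}.
\end{equation}

The vector fields $X_{ij}=\nu_ie_j-\nu_je_i$ are tangent to $\Sigma$. They are divergence free on $\Sigma$, because $S$ is symmetric. Viewing them as derivations and using \eqref{eq:cut}, we get
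\begin{equation}\label{eq:stokes}
\int X_{ij}u=0\qquad\text{for all }u\in\mathcal A .
\end{equation}
If $f$ is Lipschitz with compact support in $B_2$ and $h$ is smooth, the Gauss--Green formula gives
\begin{equation}\label{eq:jac}
\int fX_{ij}h=\int_\W\big(\pa_if\,\pa_jh-\pa_jf\,\pa_ih\big)\,dx .
\end{equation}

We have $\nabla_j=\sum_i\nu_iX_{ij}$ and $\sum_l\nu_l\nabla_jT_{kl}=\nabla_j\nu_k$. Hence
\[
S_{jk}=\sum_{i,l}T_{il}\,X_{ij}T_{kl}.
\]
Since $|\nu\otimes\nu-\nu'\otimes\nu'|\ge\min_\pm|\nu\pm\nu'|$, an even Lipschitz function of $\nu$ is a Lipschitz function of $T$. Thus $\tr(AS)$ is a sum of $n^4$ terms of the form $\Phi(x,T)\,X_{ij}T_{kl}$. We extend each $\Phi$ to a function on $\R^n\times\R^{n\times n}$ that has Lipschitz constant at most $C$ and vanishes for $x\notin B_{3/4}$.

Fix one term and write $X=X_{ij}$. Let $f(x)=\Phi(x,\Theta_r(x))$, and let $h$ be the $(k,l)$ entry of $\Theta_{r^2}$. Then $\Lip f\le C/r$ and $\Lip h\le C/r^2$. By \eqref{eq:stokes} with $u=f(T_{kl}-h)$,
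\[
\int\Phi(x,T)\,XT_{kl}=\int\big(\Phi(x,T)-f\big)XT_{kl}-\int(T_{kl}-h)\,Xf+\int f\,Xh .
\]
We estimate the three integrals on the right. By \eqref{eq:theta} and $|XT|\le C|S|$, the first is at most $CrW$ in absolute value. By \eqref{eq:theta} at scale $r^2$, the second is at most $Cr^{-1}r^2W$. By \eqref{eq:jac}, the third is at most $Cr^{-3}|\W\cap B_1|$.

Finally, $\beta=\sum_i(\beta\nu_i)\nu_i$, and each $\beta\nu_i$ is even. So $\beta=\sum_i\Phi_i(x,T)\nu_i$ with $\Phi_i$ as above. Replacing $T$ by $\Theta_r$ changes $\int\beta$ by at most $CrW$. By the Gauss--Green formula, the resulting integral is at most $Cr^{-1}|\W\cap B_1|$ in absolute value.
\end{proof}

\subsection{Proof of the area estimate}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Let $\mu=\min\{\lambda,1\}$ and let $B_{4\rho}(x)\subset B_1$. Magnify this ball to $B_4$. The mean curvature then has a fixed sign and modulus at least $\mu\rho$, and \eqref{eq:S} gives $\int_{\Sigma\cap B_2}(1+|S|^2)\le CP(B_4)$. Let $\chi$ be a cutoff between $B_{1/4}$ and $B_{1/2}$. We apply Proposition~\ref{prop:cancel} to $A=c\chi a$ and $\beta=c\chi b$, with $a,b$ as in \eqref{eq:H}. Scaling back, we find
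\[
\mu\rho\,P(B_{\rho/4}(x))\le CrP(B_{4\rho}(x))+Cr^{-3}\rho^{-1}|\W\cap B_\rho(x)| .
\]
For $\epsilon\in(0,1)$, the choice $r=\epsilon\mu\rho$ gives
\[
P(B_{\rho/4}(x))\le C\epsilon P(B_{4\rho}(x))+C\epsilon^{-3}\mu^{-4}\rho^{-5}|\W\cap B_\rho(x)| .
\]

Let $s_j=\frac78-2^{-j-3}$ and $\rho=(s_{j+1}-s_j)/4$. Sum the last inequality over a maximal $\rho/4$-separated subset of $B_{s_j}$. The balls $B_{4\rho}(x)$ lie in $B_{s_{j+1}}$ and have bounded overlap. Choosing $\epsilon=\epsilon(n,\Lambda)$ small, we obtain
\[
P(B_{s_j})\le\tfrac1{64}P(B_{s_{j+1}})+C\,32^j\mu^{-4}|\W\cap B_1|\qquad(j\ge0).
\]
Since $P(B_{7/8})$ is finite, iteration yields
\begin{equation}\label{eq:34}
P(B_{3/4})\le C\mu^{-4}|\W\cap B_1| .
\end{equation}

It remains to bound $\lambda$, and we may assume $\lambda\ge1$. By \eqref{eq:H}, $\lambda\le C(1+|S|)$ on $\Sigma$. Lemma~\ref{lem:dens}, \eqref{eq:S} and \eqref{eq:34} now give
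\[
c\lambda^2\le\lambda^2P(B_{5/8})\le C\int_{\Sigma\cap B_{5/8}}(1+|S|^2)\le CP(B_{3/4})\le C .
\]
Hence $\lambda\le C\mu$ in all cases, and the area bound follows from \eqref{eq:34}.
\end{proof}

\subsection{Rigidity in Euclidean space}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We begin with (b). Let $x\in\pa\W$ have distance $R>0$ from the compact set in the statement. Rescale $B_R(x)$ to $B_1$. The integrand and the assumed inequality are unchanged, so Theorem~\ref{thm:area} gives $R\inf H_F\le C(F,\delta)$. Hence $\pa\W$ is bounded.

In case (a), $\W$ is stable outside a compact set. Otherwise there would be infinitely many functions with disjoint compact supports and $Q<0$. Here $q=\tr(aS^2)$, so (b) applies and $\pa\W$ is bounded. By \eqref{eq:first} with $X=x$ near $\pa\W$, we have $\lambda\int x\cdot\nu=m\F(\W)>0$. Thus it is $\W$, and not its complement, that is bounded.

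We now use the Alexandrov theorem of De Rosa, Kolasi\'nski and Santilli \cite[Corollary 6.8]{DRKS}. It states that a volume-constrained critical point $E$ of $\F$, with finite volume and perimeter and with $\Hi^{n-1}(\overline{\pa^*E}\setminus\pa^*E)=0$, is equivalent to a finite union of disjoint Wulff shapes of equal radius. By \eqref{eq:first} it applies to $\W$, and the radius must be $m/\lambda$.

Finally, a connected, properly embedded hypersurface separates $\R^n$ into two smooth open sets. Since $F$ is even, one of them has $\lambda>0$.
\end{proof}

\subsection{The index controls the energy}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
Let $\ell=c\min\{1,|\lambda|^{-1}\}$, with $c$ so small that $4\ell<\min\{1,r_0\}$ and \eqref{eq:hole} holds for $\rho\le\ell$. We work in a chart $\psi_p$ and use the familiar selection of a stable annulus. The $I+1$ annuli $B_{4\rho}\setminus\overline{B}_{\rho/2}$, with $\rho=8^{-k}\ell$ and $0\le k\le I$, are disjoint. So $\W$ is stable in one of them.

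For that $\rho$, cover $B_{2\rho}\setminus B_\rho$ by boundedly many balls $B_{\rho/4}(x)$ centered in it, and apply Theorem~\ref{thm:area} in each $B_{\rho/2}(x)$. Together with \eqref{eq:hole}, this gives $P(B_\rho)\le C\lambda^{-4}\rho^{-5}|\W\cap B_{4\rho}|$. Therefore
\begin{equation}\label{eq:loc}
P(B_{8^{-I}\ell})\le C(I)\max\{\lambda^{-4},|\lambda|\}\,|\W\cap B_{4\ell}| .
\end{equation}
Summing over a net of points $p$ proves the first inequality. It also proves the second when $|\lambda|$ is bounded.

If $|\lambda|$ is large, Theorem~\ref{thm:area} shows that $\W$ is unstable in every ball of radius $C_1/|\lambda|$ centered on $\pa\W$, for some $C_1=C_1(g,F)$. At most $I$ such balls can be pairwise disjoint. So $\pa\W$ is covered by $I$ balls of radius $2C_1/|\lambda|$, and \eqref{eq:loc} gives $\F(\W)\le C(I)|\lambda|^{1-n}$.
\end{proof}

\section{Stable sets with large mean curvature}\label{sec:drop}

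In this section $M$ is closed and connected, and $F$ need not be even. We prove the following result and then deduce Theorem~\ref{thm:closed}.

\begin{theorem}\label{thm:drop}
There is $\lambda_0=\lambda_0(g,F)$ such that every volume-constrained stable set with nonempty boundary and $\lambda\ge\lambda_0$ has the properties in Theorem~\ref{thm:closed}(i).
\end{theorem}

We fix such a set $\W$ and write $r=m/\lambda$ and $P=\Hi^m(\Sigma)$. Throughout, $r$ is assumed small in terms of $g$ and $F$.

\subsection{The energy and diameter bounds}

\begin{proposition}\label{prop:diam}
For all $u\in\mathcal A$,
\begin{equation}\label{eq:poinc}
\int\big(|S|^2+r^{-2}\big)(u-\bar u)^2\le C\int|\nabla u|^2 .
\end{equation}
Moreover, $P\le Cr^m$ and $\int|S|^2\le Cr^{m-2}$. For $x\in\pa\W$ and $\rho\le r$ we have $P(B_\rho(x))\ge c\rho^m$. Finally, $\W\subset\psi_p(B_{Cr})$ for some $p\in M$.
\end{proposition}

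\begin{proof}
\emph{Step 1: The Poincar\'e inequality.} By \eqref{eq:H}, $|S|\ge c/r$. So \eqref{eq:q} gives $q\ge c(|S|^2+r^{-2})$. Let $u\in\mathcal A$ have mean zero, and fix $\phi\in C_c^\infty(\Sigma)$ with $\int\phi=1$. The functions $u_j=\zeta_ju-(\int\zeta_ju)\phi$ have mean zero and compact support in $\Sigma$, so $Q(u_j)\ge0$. By \eqref{eq:cut} and Fatou's lemma,
\[
\int qu^2\le\int a(\nabla u,\nabla u).
\]
This proves \eqref{eq:poinc}.

\emph{Step 2: Concentration of area.} Fix a smooth embedding $\iota:M\to\R^N$ and let $f=|\iota-\bar\iota|$. Applying \eqref{eq:poinc} to the components of $\iota$ gives
\begin{equation}\label{eq:f}
\int\big(|S|^2+r^{-2}\big)f^2\le CP .
\end{equation}
Let $p$ minimize $f$ on $M$, and put $d=d_g(\cdot,p)$. Then $d\le C|\iota-\iota(p)|\le 2Cf$, so $\int d^2\le Cr^2P$. The part of $\Sigma$ outside $\psi_p(B_{Rr})$ therefore has area at most $CR^{-2}P$. Fix $R$ large and apply \eqref{eq:mink} in the chart $\psi_p$ with $\rho=Rr$. We get
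\[
cP\le\lambda\int\eta\,x\cdot\nu .
\]
By the Gauss--Green formula the right side is at most $C\lambda(Rr)^n$, so $P\le Cr^m$. It is also at most $C\lambda\int d\le C\lambda P\bar f$, so $\bar f\ge cr$.

\emph{Step 3: Curvature and density.} By \eqref{eq:f}, and by \eqref{eq:poinc} applied to $f$,
\[
\bar f^2\int|S|^2\le2\int|S|^2f^2+2\int|S|^2(f-\bar f)^2\le CP .
\]
Hence $\int|S|^2\le Cr^{-2}P\le Cr^{m-2}$. Since $P\bar u^2\le\int u^2$, another use of \eqref{eq:poinc} gives
\[
\int|S|^2u^2\le C\int\big(|\nabla u|^2+r^{-2}u^2\big)\qquad\text{for all }u\in\mathcal A .
\]
In a chart, the Euclidean shape operator is bounded by $C(1+|S|)$. So \eqref{eq:S} holds in every chart magnified by $1/r$, and Lemma~\ref{lem:dens} gives the lower density bound.

\emph{Step 4: Diameter.} If $x\in\pa\W$ and $d(x)\ge2r$, then
\[
c\,d(x)^2r^m\le\int d^2\le Cr^{m+2}.
\]
Thus $\pa\W\subset\psi_p(B_{Cr})$. By \eqref{eq:mink} with $\rho=Cr$, we have $\int x\cdot\nu>0$. So it is $\W$, and not its complement, that lies in this ball.
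\end{proof}

\subsection{Closeness to a Wulff shape, qualitatively}\label{ssec:qual}
We now pass to the set $E=r^{-1}\psi_p^{-1}(\W)\subset B_C$. From here on $\Sigma,\nu,S,L,Q$ and all averages refer to $E$ and the Euclidean metric. The set $E$ is volume-constrained stable, with mean curvature $m$, for the integrand $F_p(rx,\nu)$. Put
\[
F_0=F_p(0,\cdot),\qquad a_0=D^2F_0(\nu),
\]
and let $K$ be the Wulff shape of $F_0$. In the notation of \eqref{eq:H} and Lemma~\ref{lem:L},
\begin{equation}\label{eq:err}
|a-a_0|+|b|\le Cr,\qquad|\mathbf b|\le Cr(1+|S|).
\end{equation}
Proposition~\ref{prop:diam} gives a lower density bound at scales at most $1$, together with
\begin{equation}\label{eq:bounds}
c\le\Hi^m(\Sigma)\le C,\qquad\int|S|^2\le C,\qquad\int(u-\bar u)^2\le C\int|\nabla u|^2\quad\text{for }u\in\mathcal A .
\end{equation}

In particular $\int|q|\le C$, and $Q$ is defined on $\mathcal A$. By \eqref{eq:cut}, $Q(u,w)=-\int uLw$ whenever $u,w\in\mathcal A$, $w$ is smooth and $Lw\in L^1$. As in Step 1 above, $Q(u-\bar u)\ge0$ for $u\in\mathcal A$. Since $Q(u-\bar u)=Q(u)+2\bar u\int qu-\bar u^2\int q$, it follows that
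\begin{equation}\label{eq:almost}
Q(u)\ge-C\|u\|_\infty\Big|\int u\Big|\qquad\text{for all }u\in\mathcal A .
\end{equation}

Define
\[
\xi=x-DF_0(\nu),\qquad\D=\tr\big((a_0S-\mathrm{Id})^2\big),
\]
where $a_0S$ acts on the tangent plane. On a translate of $\pa K$, the map $\xi$ is constant and equal to the translation. The operator $a_0S$ is conjugate to the symmetric operator $a_0^{1/2}Sa_0^{1/2}$. Therefore $|\nabla\xi|^2=|\mathrm{Id}-a_0S|^2\le C\D$, and \eqref{eq:bounds} gives
\begin{equation}\label{eq:xi}
\int|\xi-\bar\xi|^2\le C\int\D .
\end{equation}

\begin{lemma}\label{lem:umb}
We have $\int\D\le Cr$.
\end{lemma}

\begin{proof}
Let $w=F_0(\nu)-x\cdot\nu$. By \eqref{eq:first} with $X=x$ near $\overline E$, we have $\int w=O(r)$. By \eqref{eq:H} and \eqref{eq:err}, $\tr(a_0S)=m+O(r(1+|S|))$. Lemma~\ref{lem:L} then gives
\[
L(x\cdot\nu)=m+O\big(r(1+|S|)\big),\qquad Lw=\D+O\big(r(1+|S|^2)\big).
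\]
Using \eqref{eq:bounds}, we compute
\[
Q(w)=Q(F_0(\nu),w)-Q(w,x\cdot\nu)=-\int F_0(\nu)Lw+\int wL(x\cdot\nu)=-\int F_0(\nu)\D+O(r).
\]
By \eqref{eq:almost}, $Q(w)\ge-Cr$, and the lemma follows.
\end{proof}

Let $z=\bar\xi$, so that $|z|\le C$. We replace $E$ by $E-z$ and the integrand by $F_p(r(x+z),\nu)$. All the estimates above remain valid, and now $\bar\xi=0$.

\begin{lemma}\label{lem:graph}
The boundary of $E$ is smooth, and $\pa E=\{(1+\varphi(y))y:y\in\pa K\}$. For each $k$, $\|\varphi\|_{C^k}\to0$ as $r\to0$, uniformly in $\W$. Moreover, $x\cdot\nu\ge c$ on $\pa E$.
\end{lemma}

\begin{proof}
\emph{Step 1: The tilt is small in measure.} The map $DF_0:S^{n-1}\to\pa K$ is a diffeomorphism. Its inverse is the outer normal $N$ of $K$, which we extend zero-homogeneously. By \eqref{eq:xi} and Lemma~\ref{lem:umb}, $|\xi|\le r^{1/4}$ outside a set $\mathcal B\subset\Sigma$ of measure at most $Cr^{1/2}$. Off $\mathcal B$ we thus have
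\[
\operatorname{dist}(x,\pa K)\le r^{1/4},\qquad|\nu-N(x)|\le Cr^{1/4}.
\]
By the lower density bound, all of $\pa E$ lies within $o(1)$ of $\pa K$. Hence there is a radius $\rho\in(0,1)$, independent of $r$, with the following property: for $x_0\in\pa E$ and $e=N(x_0)$, we have $\nu\cdot e\ge3/4$ on $(\Sigma\setminus\mathcal B)\cap B_\rho(x_0)$.

\emph{Step 2: The tilt is uniformly small.} Let $\tau\in[\frac12,\frac34]$ and $w=\tau-\nu\cdot e$. Lemma~\ref{lem:L} with $\Psi(\nu)=\tau|\nu|-\nu\cdot e$ gives $Lw\ge c|S|^2-C$. Let $0\le\eta\le1$ be a Lipschitz cutoff, and let $\mu$ be the measure of $\{w>0\}\cap\operatorname{spt}\eta$. By \eqref{eq:almost},
\[
-C\mu\le Q(\eta w_+)=\int w_+^2\,a(\nabla\eta,\nabla\eta)-\int\eta^2w_+Lw .
\]
Therefore $\int\eta^2w_+|S|^2\le C(1+\Lip\eta)^2\mu$. Since $|\nabla w|\le|S|$, inequality \eqref{eq:MS} and Cauchy--Schwarz yield
\[
\|\eta w_+^2\|_{L^{m/(m-1)}}\le C\mu\Lip\eta+C\int\eta w_+|S|\le C(1+\Lip\eta)\mu .
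\]
Now set
\[
\tau_j=\tfrac12+2^{-j-2},\qquad\rho_j=\tfrac\rho2(1+2^{-j}),\qquad\mu_j=\Hi^m\big(\{\nu\cdot e<\tau_j\}\cap B_{\rho_j}(x_0)\big).
\]
Take $\tau=\tau_j$, and let $\eta$ be a cutoff between $B_{\rho_{j+1}}(x_0)$ and $B_{\rho_j}(x_0)$. We obtain
\[
\mu_{j+1}\le(C\rho^{-1}8^j\mu_j)^{m/(m-1)} .
\]
By Step 1, $\mu_0\le Cr^{1/2}$. So $\mu_j\to0$ if $r$ is small, and $\nu\cdot e\ge\frac12$ on $\Sigma\cap B_{\rho/2}(x_0)$.

\emph{Step 3: Smoothness.} By Step 2, in $B_{\rho/2}(x_0)$ the function $1_E$ is nonincreasing in every direction within angle $\pi/6$ of $e$. In a smaller cylinder of fixed size, $E$ is therefore the subgraph of a function with bounded Lipschitz constant. By \eqref{eq:first}, this function is a weak solution of a uniformly elliptic Euler--Lagrange equation with smooth coefficients. The De Giorgi--Nash and Schauder estimates bound all of its derivatives in the interior, uniformly in $r$. In particular $Z=\emptyset$.

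The map $\xi$ is now uniformly Lipschitz on $\Sigma$ and small in $L^2$, so $\sup|\xi|\to0$. Hence $x\cdot\nu=F_0(\nu)+\xi\cdot\nu\ge c$. Every ray from the origin exits $E$ at each point where it meets $\pa E$, so $\pa E$ is a radial graph over $\pa K$. The function $\varphi$ is bounded in every $C^k$. Since $x-\xi\in\pa K$, it also satisfies
\begin{equation}\label{eq:phixi}
|\varphi(y)|\le C|\xi(x)|\qquad\text{for }x=(1+\varphi(y))y .
\end{equation}
The lemma follows by interpolation.
\end{proof}

\subsection{Quantitative closeness}

\begin{proof}[Proof of Theorem~\ref{thm:drop}]
Let $H_0=\tr(a_0S)$. By Lemma~\ref{lem:graph} and \eqref{eq:H}, $H_0-m=O(r)$ in every $C^k$. The anisotropic Minkowski formulas of He and Li \cite{HL} state that on any smooth closed hypersurface,
\[
\int H_0\,x\cdot\nu=m\int F_0(\nu),\qquad\int\big(H_0^2-\tr((a_0S)^2)\big)\,x\cdot\nu=(m-1)\int F_0(\nu)H_0 .
\]
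Let $\D^\circ=\tr((a_0S)^2)-H_0^2/m=\D-(H_0-m)^2/m$, which is nonnegative. The two formulas give
\[
\int\D^\circ\,x\cdot\nu=\frac{m-1}m\int(H_0-m)\big(H_0\,x\cdot\nu-mF_0(\nu)\big).
\]
The last factor equals $(H_0-m)\,x\cdot\nu+m\,\xi\cdot\nu$. Using $x\cdot\nu\ge c$ and \eqref{eq:xi}, we find
\[
\int\D\le Cr^2+Cr\Big(\int\D\Big)^{1/2}.
\]
So $\int\D\le Cr^2$, and $\|\varphi\|_{L^2}\le Cr$ by \eqref{eq:xi} and \eqref{eq:phixi}. Now subtract the equation $H_0=m$ of $\pa K$ from the equation $H_0=m+O(r)$ of $\pa E$. This shows that $\varphi$ solves a linear, uniformly elliptic equation on $\pa K$. Its coefficients are bounded in every $C^k$, and its right side is $O(r)$ in every $C^k$. Hence $\|\varphi\|_{C^k}\le C_kr$.

Next we recenter at $p'=\psi_p(rz)$. The map $y\mapsto r^{-1}\exp_{p'}^{-1}\psi_p(r(z+y))$ takes $E$ to $r^{-1}\exp_{p'}^{-1}(\W)$. On bounded sets it differs from the linear map $d\psi_p(rz)$ by $O(r)$ in every $C^k$. By Section~\ref{ssec:charts}, this linear map takes the Wulff shape of $F_p(rz,\cdot)$ to $K_{p'}$. The boundary of that Wulff shape is $O(r)$-close to $\pa K$ in every $C^k$. This proves the representation of $\W$, with $p'$ in place of $p$.

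To locate the center, take $X$ constant near $\overline E$ in \eqref{eq:first}. We get $\int_{\pa E}(D_xF_p)(r(x+z),\nu)=0$, and therefore
\[
\int_{\pa K}(D_xF_p)(0,N)\,d\Hi^m=O(r).
\]
The left side is the gradient at $x=0$ of the volume of the convex body with support function $F_p(x,\cdot)$. That volume is $\mathcal V(\psi_p(x))$. Since $d_g(p,p')\le Cr$, we conclude that $|d\mathcal V(p')|\le Cr$.

Finally, $\W$ is connected and lies in a strongly convex ball, and $\pa\W$ has positive definite second fundamental form. Consider the pairs in $\W\times\W$ whose minimizing geodesic lies in $\W$. This set is nonempty and open. It is also relatively closed, because a geodesic contained in $\overline\W$ cannot touch $\pa\W$ at an interior time. So $\W$ is geodesically convex.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Choose $\lambda_0$ so large that Theorem~\ref{thm:drop} holds for both $F$ and $F(x,-\nu)$, and that the sets it describes have volume less than $|M|/2$. If $\lambda\ge\lambda_0$, we are in case (i). If $\lambda\le-\lambda_0$, then $M\setminus\overline\W$ is a drop for the reflected integrand, which contradicts $|\W|\le|M|/2$.

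Suppose that $|\lambda|<\lambda_0$. Volume-constrained stability implies that the index is at most $1$. Work in a chart centered at a point of $\Sigma$, and fix $\rho=\rho(g,F)$ for which \eqref{eq:hole} holds. Then $\Sigma$ contains a point $x'\in B_{2\rho}\setminus B_\rho$. The balls $B_{\rho/2}$ and $B_{\rho/2}(x')$ are disjoint, so $\W$ is stable in one of them. Lemma~\ref{lem:dens} gives $\F(\W)\ge c_0$. If $F$ is even, Corollary~\ref{cor:index} with $I=1$ gives $\lambda^4\F(\W)\le C|\W|$.
\end{proof}

\end{document}
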